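# Generic spectra of elliptic systems: Dirac operators, Hodge Laplacians and conformally covariant operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a self-adjoint elliptic operator on a vector bundle over a closed connected manifold of dimension $n\ge3$. We prove that, for a generic scalar weight or potential, its nonzero eigenspaces are irreducible under the algebra of bundle endomorphisms commuting with $P$. No further condition on the symbol and no unique continuation property is needed. It follows that the nonzero Dirac eigenvalues of a generic metric are simple in every dimension $n\geq 3$, as conjectured by Dahl. We also determine the generic multiplicities of natural conformally covariant operators on irreducible bundles, and of the Hodge Laplacian in every degree. The last result proves a conjecture of Gier and Hislop. The geometric results hold inside every conformal class.

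## 1. Introduction

Throughout, $M$ is closed and connected, of dimension $n\ge 3$. A property holds for **generic metrics** if it holds on a residual set of smooth metrics and also on a residual subset of each conformal class.

### Previous results

For scalar operators, generic simplicity of eigenvalues goes back to Albert [Al], Uhlenbeck [U] and Bleecker–Wilson [BW]. Recently Morozov and Shelukhin [MS], extending Zelditch [Z], proved generic irreducibility of eigenspaces for scalar Laplace-type operators with finite symmetry. Their method requires strong unique continuation and a condition on the symbol, and they leave vector bundles and the Dirac operator to future work.

For metric perturbations of operators on bundles, the best results I know are the following.

* **Dirac operator.** Dahl [D] proved generic simplicity, over $\mathbb H$, of the nonzero eigenvalues in dimensions 2 and 3. He conjectured generic simplicity in all dimensions. Ammann, Dahl and Humbert [ADH] determined the generic dimension of the kernel.
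* **Hodge Laplacian.** Millman [Mi] observed forced multiplicities in the middle degree. Enciso and Peralta-Salas [EP] proved generic simplicity for $n=3$. Gier and Hislop [GH] obtained generic multiplicity two on coexact 2-forms for $n=5$. They conjectured that on coexact $p$-forms with $n=2p+1$ the generic multiplicity is one for odd $p$ and two for even $p$.
* **Conformally covariant operators.** Canzani [C] proved generic simplicity of the nonzero eigenvalues assuming that there are no *rigid* eigenspaces. These are eigenspaces of dimension at least two whose unit elements all have the same pointwise length. Assuming unique continuation instead, she bounded the generic multiplicity by the rank of the bundle. She conjectured that rigid eigenspaces are absent for a dense set of metrics.

### New results

Fix a smooth positive density on $M$ and a real Euclidean vector bundle $E$. Hermitian bundles are regarded as real bundles. For a differential operator $P$ on $E$ put
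$$\mathcal A(P)=\{U\in C^\infty(\operatorname{End}_{\mathbb R}E):UP=PU\}.$$

**Theorem 1.** *Let $P$ be elliptic and formally self-adjoint, of order $m\ge1$, with smooth coefficients.*

1. *For a residual set of $f\in C^\infty(M)$, each space $\ker(P-\lambda e^f)$ with $\lambda\neq0$ is zero or an irreducible $\mathcal A(P)$-module.*
2. *For a residual set of $V\in C^\infty(M)$, each eigenspace of $P+V$ is an irreducible $\mathcal A(P)$-module.*

This is optimal: scalar perturbations commute with $\mathcal A(P)$, so they cannot split an irreducible eigenspace.

**Theorem 2 (Dahl's conjecture).** *Let $M$ have a spin structure. For generic metrics, every nonzero Dirac eigenvalue has complex multiplicity*

* *one, if $n\equiv0,1,5,6,7\pmod 8$;*
* *two, that is, quaternionic multiplicity one, if $n\equiv2,3,4\pmod 8$.*

*If $n\equiv3\pmod4$, then for generic metrics no two nonzero eigenvalues are opposite.*

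**Theorem 3 (Hodge Laplacian).** *For generic metrics the following hold for all $0\le p,p'\le n-1$.*

1. *The eigenvalues of $\Delta$ on real coexact $p$-forms are simple, unless $M$ is orientable, $n=2p+1$ and $p$ is even. In that case they all have multiplicity two.*
2. *The coexact spectra in degrees $p\ne p'$ are disjoint, unless $M$ is orientable and $p+p'=n-1$. In that case they coincide.*

The positive spectrum on all $p$-forms is the union of the coexact spectra in degrees $p$ and $p-1$. Thus Theorem 3 gives all generic multiplicities of the Hodge Laplacian. Part 1 contains the Gier–Hislop conjecture.

As in [C], a family $P_g$ is *conformally covariant* if its coefficients depend continuously on $g$ and
$$P_{e^fg}=\kappa^{-1}e^{-bf/2}P_g\,e^{af/2}\kappa ,\qquad a\ne b, \tag{1}$$
for a bundle isometry $\kappa$. We call it *natural* if the following hold.

* The bundle is associated to a representation $W$ of $SO(n)$ or $Spin(n)$.
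* The map $\kappa$ is induced by rescaling frames.
* Up to terms of order at most $m-2$, $P_g$ is an equivariant contraction of the $m$-th Levi-Civita derivative.

The last condition holds for scale-homogeneous universal polynomial expressions in the connection and curvature, because curvature has weight two.

**Theorem 4.** *Let $P_g$ be elliptic, formally self-adjoint and conformally covariant, of order $m\geq1$.*

1. *For generic metrics, every nonzero eigenspace is irreducible under $\mathcal A(P_g)$.*
2. *Suppose $P_g$ is natural and complex linear, and $W$ is an irreducible unitary representation. Then for generic metrics all nonzero eigenvalues are simple, unless $W$ has a quaternionic structure commuting with $P_g$. In that case they all have complex multiplicity two.*

In the exceptional case the unit quaternions act transitively on the unit sphere of each nonzero eigenspace, which is therefore rigid. So for the nonzero eigenvalues of these operators, a quaternionic structure is the only obstruction to Canzani's conjecture.

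We do not study kernels of the geometric operators, or dimension two. Theorem 1 is false on the circle, as $i\partial_x\oplus2i\partial_x$ shows.

### Method

The first variation of an eigenvalue sees only the pointwise length of eigensections. We use variations of all orders in rapidly oscillating directions, in the spirit of higher-order linearization in inverse problems [KLU].

The $k$-th variation is a sum over all orderings of $k$ perturbations. For $n\ge3$ these orderings can be separated by their poles at complex frequencies (§3). Hence the unit vectors of an eigenspace that cannot be split are indistinguishable by the *noncommutative* algebra generated by $P$ and the functions. As in the uniqueness of the GNS representation, this yields local symmetries. An analysis of the Green kernel makes them global (§4).

## 2. Stable eigenvalues

We write $(\cdot,\cdot)$ for the pointwise inner product, extended complex **bilinearly**, and $\langle\cdot,\cdot\rangle$ for its integral. We study the equation
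$$Pu=\lambda e^{fA}u$$
in two settings.

**(E)** $P$ is as in Theorem 1, and $A=1$.

**(H)** A metric $g$ is fixed, $E=\bigoplus_{p=0}^{n-1}E_p$ with $E_p=\Lambda^p\oplus\Lambda^{p+1}$, and on $E_p$
$$P(\alpha,\beta)=(\delta\beta,d\alpha),\qquad A(\alpha,\beta)=\big((n-2p)\alpha,\ (2p+2-n)\beta\big).$$

In case (H), for $\lambda\ne0$,
$$\ker(P-\lambda)=\bigoplus_p\{(\alpha,\lambda^{-1}d\alpha):\alpha\in\Omega^p(M),\ \delta d\alpha=\lambda^2\alpha\}. \tag{2}$$
The map $(\alpha,\beta)\mapsto(\alpha,e^{(2p+2-n)f}\beta)$ conjugates $e^{-fA}P$ to the operator $P$ of the metric $e^{2f}g$.

In both cases $P$ is essentially self-adjoint, and its nonzero spectrum consists of isolated eigenvalues of finite multiplicity. In case (H) this follows from the Hodge decomposition. The operator $P_f=e^{-fA}P$ is self-adjoint for $\langle e^{fA}\cdot,\cdot\rangle$, on a domain independent of $f$.

For $\lambda\ne0$ put $L=P-\lambda$. There is a differential operator $K$ such that
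$$KL=LK=T\quad\text{is elliptic}. \tag{3}$$
In case (E) take $K=1$. In case (H), $P$ commutes with $\Delta$ and $P^3=P\Delta$, so we take
$$K=\lambda^{-1}(P^2-\Delta)+P+\lambda,\qquad T=\Delta-\lambda^2. \tag{4}$$
Put $\mu=\operatorname{ord}T-\operatorname{ord}K$. Thus $\mu=m$ in case (E) and $\mu=0$ in case (H).

In a family of operators, call an eigenvalue *stable* at a parameter value if it does not split for nearby parameter values.

**Lemma 2.1.** *In each of the families in Theorems 1–4, all nonzero eigenvalues are stable for a residual set of parameters. For $P+V$ this holds for all eigenvalues.*

*Proof.* The eigenvalues, counted with multiplicity, vary continuously by standard perturbation theory; see [C, §7] for variations of the metric. Let $I$ be an open interval with rational endpoints and $0\notin\bar I$. For $P+V$, drop the last condition.

The number of distinct eigenvalues in $I$ is lower semicontinuous and locally bounded. It is therefore locally constant on an open dense set of parameters. Intersect these sets over all $I$. ∎

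Stability under all metric variations implies stability under conformal variations. So we need only study stable eigenvalues of $P_f$. We may assume that the parameter is $f=0$: in case (E) replace $P$ by $e^{-f/2}Pe^{-f/2}$, which does not change $\mathcal A(P)$, and in case (H) change the metric.

**Lemma 2.2.** *Let $\lambda\ne0$ be stable at $f=0$, and let $\mathcal E=\ker(P-\lambda)$. On a ball $\mathcal B$ about $0$ in $C^0(M)$ there are real analytic maps $f\mapsto\lambda(f)\neq0$ and $f\mapsto u_f\in L^2$, for $u\in\mathcal E$, with $\lambda(0)=\lambda$ and $u_0=u$, such that:*

1. *The map $u\mapsto u_f$ is a linear isomorphism onto $\mathcal E_f=\ker(P-\lambda(f)e^{fA})$, and $\langle e^{fA}u_f,v_f\rangle=\langle u,v\rangle$.*
2. *If $u,w\in\mathcal E$ are orthogonal, then $(Ae^{fA}u_f,w_f)=0$ on $M$.*
3. *In case (E), $(Uu)_f=Uu_f$ for $U\in\mathcal A(P)$.*

*Proof.* For $z$ on a small circle about $\lambda$, the resolvent $(P_f-z)^{-1}=(P-ze^{fA})^{-1}e^{fA}$ is analytic in small $f\in C^0(M)$. So are the Riesz projection $\Pi_f$, the operator $P_f\Pi_f$, and $\lambda(f)=\operatorname{tr}(P_f\Pi_f)/\dim\mathcal E$.

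Stability gives $P_f\Pi_f=\lambda(f)\Pi_f$ for $f$ near $0$ in $C^\infty$. Analytic continuation along rays and density extend this identity to $\mathcal B$.

Define the positive operator $\Gamma_f$ on $\mathcal E$ by $\langle\Gamma_fu,v\rangle=\langle e^{fA}\Pi_fu,\Pi_fv\rangle$, and set $u_f=\Pi_f\Gamma_f^{-1/2}u$. This gives part 1. Since $\mathcal A(P)$ is closed under transposition and commutes with $\Pi_f$, it commutes with $\Gamma_f$. This gives part 3.

Finally, differentiate $Pu_f=\lambda(f)e^{fA}u_f$ in a direction $h$ and pair with $w_f$. The result is $\lambda(f)\int h\,(Ae^{fA}u_f,w_f)=0$ for every $h$, which is part 2. ∎

## 3. Separating the orderings

Fix $\lambda\ne0$ and a coordinate ball $\Omega$ with an orthonormal frame of $E$ in which $A$ is constant. For a differential operator $B$ write $B(\eta)=e^{-i\eta\cdot x}Be^{i\eta\cdot x}$, and write $\sigma_B$ for its principal symbol.

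For real $\eta\ne0$, the leading coefficient in $\tau$ of $T(\tau\eta)$ is the invertible matrix $\sigma_T(x,\eta)$. A geometric series therefore gives a formal inverse of $L(\tau\eta)$:
$$R(\tau\eta)=K(\tau\eta)T(\tau\eta)^{-1}=\sum_{j\ge0}\tau^{-\mu-j}R_j(\eta).$$
Each $R_j(\eta)$ is a differential operator in $x$, homogeneous of degree $-\mu-j$ in $\eta$. Its coefficients and their $x$-derivatives are polynomials in $\eta$ divided by powers of $q(x,\eta)=\det\sigma_T(x,\eta)$.

Let $\mathcal X$ consist of the operators
$$R_j(\eta)\quad(\mu+j>0)\qquad\text{and}\qquad R_0(\eta)-R_0(\eta'),$$
for real $\eta,\eta'\neq0$. Let $\mathfrak B$ be the complex algebra generated by $C^\infty(\Omega)$ and the operators $XA$ with $X\in\mathcal X$.

**Proposition 3.1.** *Let $f\mapsto\lambda(f)\in\mathbb R$ and $f\mapsto u_f,w_f\in L^2(\Omega;E)$ be smooth maps on a neighbourhood of $0$ in some $C^s(M)$, with $\lambda(0)=\lambda$. Suppose that for all smooth $f$ in this neighbourhood, $u_f$ and $w_f$ are annihilated by $P-\lambda(f)e^{fA}$ on $\Omega$, and*
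$$(Ae^{fA}u_f,w_f)=0\quad\text{on }\Omega. \tag{5}$$
*Then, pointwise on $\Omega$,*
$$(ABu_0,w_0)+(Au_0,Bw_0)=0\qquad\text{for all }B\in\mathfrak B. \tag{6}$$

The proof needs an algebraic lemma. Write $[j]=\{1,\dots,j\}$. For vectors $\xi_1,\dots,\xi_k$ and $I\subset[k]$, put $\xi_I=\sum_{i\in I}\xi_i$. We use $\eta_j=\xi_{[j]}$, $1\le j\le k$, as independent variables.

**Lemma 3.2.** *Let $q$ be a nonconstant homogeneous polynomial on $\mathbb C^n$, $n\geq3$, with no nonzero real zeros. Put $\mathcal P=\mathbb C[\eta]$ and $\mathcal R=\mathcal P[1/q]$. Suppose that $\Phi(\eta_1,\dots,\eta_k)\in\mathcal R^{\otimes k}$ equals $\sum_{j=1}^k\Phi_j$, where $\Phi_j$ is a polynomial divided by a product of powers of the $q(\xi_I)$ with $I\ne\emptyset,[j]$. Then $\Phi$ has image zero in $(\mathcal R/\mathcal P)^{\otimes k}$.*

*Proof.* Call a nonempty set $I$ non-initial if it is not of the form $[j]$. Multiply $\Phi_j$ by a high power of the product of the $q(\xi_I)$ over non-initial $I$. The result lies in $\mathcal R^{\otimes k}$ and is polynomial in $\eta_j$, so it has image zero. It therefore suffices to prove that multiplication by $q(\xi_I)$ is injective on $(\mathcal R/\mathcal P)^{\otimes k}$ for non-initial $I$.

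This module is the increasing union of the modules $(q^{-N}\mathcal P/\mathcal P)^{\otimes k}$. Each of these has a finite filtration whose quotients are integral domains $\mathbb C[Z_1\times\dots\times Z_k]$, where the $Z_j$ are irreducible components of the cone $\{q=0\}$. So we must show that $q(\xi_I)$ does not vanish identically on such a product.

Since $I$ is non-initial, $\xi_I$ is a signed sum of at least two of the $\eta_j$. Set all but two of these equal to zero. If $q(\xi_I)$ vanished identically, we would get $Z_i+Z_j\subset\{q=0\}$ for some $i\neq j$.

The Zariski closure of $Z_i+Z_j$ would then be a proper irreducible subvariety containing the hypersurfaces $Z_i$ and $Z_j$, so it would equal both. The cone $Z_i$ would be closed under addition, hence a complex hyperplane. But for $n\ge3$ every complex hyperplane contains a nonzero real vector. This is a contradiction. ∎

*Proof of Proposition 3.1.* Fix $k\ge1$, functions $a_1,\dots,a_k\in C_c^\infty(\Omega)$, and real vectors $\xi_1,\dots,\xi_k$ with $\xi_I\ne0$ for all $I\neq\emptyset$. For $\tau\ge1$ put $f_j=a_je^{i\tau\xi_j\cdot x}$.

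Let $u_I,w_I,\lambda_I$ be the mixed derivatives at $f=0$ in the directions $f_j$, $j\in I$, with derivatives extended complex multilinearly. Their norms are $O(\tau^{s|I|})$. Write $f^I=\prod_{j\in I}f_j$ and $a^I=\prod_{j\in I}a_j$. Differentiating the equation gives
$$Lu_I=\sum_{\substack{I=I_1\sqcup I_2\sqcup I_3\\ I_3\ne I}}\lambda_{I_1}A^{|I_2|}f^{I_2}u_{I_3}. \tag{7}$$

**Step 1: asymptotics.** Call a family $b(x,\tau)$ *moderate* if $\tau^{-N}b$ is bounded in $C^\infty(\Omega)$ for some $N$. We claim that
$$u_I=\sum_{J\subset I}e^{i\tau\xi_J\cdot x}u_{I,J} \tag{8}$$
with moderate amplitudes. We also claim that $u_{I,I}$ has an asymptotic expansion $\hat u_I$ in powers of $\tau^{-1}$, determined by
$$\hat u_\emptyset=u_0,\qquad \hat u_I=\lambda R(\tau\xi_I)\sum_{J\subsetneq I}A^{|I\setminus J|}a^{I\setminus J}\hat u_J. \tag{9}$$

For $I=\emptyset$ this holds because $u_0$ is smooth by (3). For $I\neq\emptyset$, by induction the right side of (7) has the form $\sum_{J\subset I}e^{i\tau\xi_J\cdot x}b_J$ with $b_J$ moderate. The only contributions to $b_I$ have $I_1=\emptyset$ and use the amplitude $u_{I_3,I_3}$.

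For $J\ne\emptyset$, let $u_{I,J}$ be a Borel sum of $\sum_j\tau^{-\mu-j}R_j(\xi_J)b_J$. Then
$$L(e^{i\tau\xi_J\cdot x}u_{I,J})=e^{i\tau\xi_J\cdot x}b_J+O(\tau^{-\infty})\quad\text{in }C^\infty(\Omega),$$
and (9) holds. Define $u_{I,\emptyset}$ by (8). It is polynomially bounded in $L^2_{\rm loc}$, and $Tu_{I,\emptyset}=KLu_{I,\emptyset}$ is moderate. By interior elliptic estimates, $u_{I,\emptyset}$ is moderate. This proves the claims. They hold equally for $w$.

**Step 2: a formal identity.** Differentiate (5) in the directions $f_1,\dots,f_k$, insert (8), and integrate against $\chi e^{-i\tau\xi_{[k]}\cdot x}$ with $\chi\in C_c^\infty(\Omega)$. A term with frequency $\xi_J$, $J\ne[k]$, contributes $O(\tau^{-\infty})$, because $\xi_{[k]\setminus J}\neq0$. As $\chi$ is arbitrary, we obtain the identity of formal series
$$\sum_{[k]=I_1\sqcup I_2\sqcup I_3}a^{I_1}\big(A^{1+|I_1|}\hat u_{I_2},\hat w_{I_3}\big)=0. \tag{10}$$

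**Step 3: poles.** Fix $x\in\Omega$ and let $q=q(x,\cdot)$. Each coefficient of (10) is a rational function of the $\xi_j$. It vanishes on an open set of real frequencies, hence identically.

By (9), $\hat u_I$ is a sum over chains $\emptyset\neq J_1\subsetneq\dots\subsetneq J_t=I$, and the denominator of each term involves only $q(\xi_{J_1}),\dots,q(\xi_{J_t})$. Consequently, a term of (10) can involve all of $q(\eta_1),\dots,q(\eta_k)$ only if $I_2$ or $I_3$ is $[k]$ and the chain is $[1]\subset\dots\subset[k]$.

For $\mathbf j=(j_1,\dots,j_k)$ put
$$B_{\mathbf j}=R_{j_k}(\eta_k)Aa_k\cdots R_{j_1}(\eta_1)Aa_1,\qquad \Psi_{\mathbf j}=(AB_{\mathbf j}u_0,w_0)(x)+(Au_0,B_{\mathbf j}w_0)(x).$$
Lemma 3.2 shows that $\sum_{|\mathbf j|=N}\Psi_{\mathbf j}$ has image zero in $(\mathcal R/\mathcal P)^{\otimes k}$ for every $N$. The summands have different multidegrees, so each $\Psi_{\mathbf j}$ has image zero.

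There are no nonzero polynomials of negative degree, and those of degree zero are constants. Thus $\Psi_{\mathbf j}$ is a sum, over the indices $i$ with $\mu+j_i=0$, of functions independent of $\eta_i$. Taking a difference of two values in each of these variables gives zero.

This proves (6) for $B=X_kAa_k\cdots X_1Aa_1$ with $X_i\in\mathcal X$. The case $B=1$ is (5). The identity is local and is preserved by left multiplication by functions, so it holds on all of $\mathfrak B$. ∎

## 4. Proof of Theorem 1

We work in case (E).

### 4.1. The algebra generated by $P$ and the functions

Let $\mathfrak D_0$ be the real algebra generated by $P$ and $C^\infty(M)$. Let $\mathfrak D$ be the set of limits of sequences in $\mathfrak D_0$ of bounded order, with $C^\infty$ convergence of coefficients. It is an algebra of differential operators, closed under formal adjoints. It does not change when $P$ is replaced by $e^{-f/2}Pe^{-f/2}$.

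**Lemma 4.1.** *Under the hypotheses of Proposition 3.1, pointwise on $\Omega$,*
$$(B_1u_0,B_2w_0)+(B_1w_0,B_2u_0)=0\qquad\text{for all }B_1,B_2\in\mathfrak D .$$

*Proof.* Here $\mu>0$, so every $R_j=R_j(\eta)$ lies in $\mathfrak B$. Write $L(\tau\eta)=\sum_{j=0}^m\tau^{m-j}L_j$. By Cayley–Hamilton, $L_0=R_0^{-1}\in\mathfrak B$. The identity $L(\tau\eta)R(\tau\eta)=1$ gives
$$L_j=-\sum_{i<j}L_iR_{j-i}L_0\qquad(j\geq1).$$
By induction $L=L_m\in\mathfrak B$. Hence (6) holds on $\mathfrak D_0$, and by continuity on $\mathfrak D$. Apply it to $B=B_2^*\chi B_1$ with $\chi\in C_c^\infty(\Omega)$, and integrate. ∎

**Lemma 4.2.** *There is a connection $\nabla$ on $E$ with $\nabla_Y\in\mathfrak D$ for every vector field $Y$.*

*Proof.* In a chart with an orthonormal frame, write $P=\sum P_\alpha\partial^\alpha$ and $\mathsf p(\eta)=\sum_{|\alpha|=m}P_\alpha\eta^\alpha$. The matrix
$$\mathsf s(\eta)=(-1)^m\mathsf p(\eta)^2=\mathsf p(\eta)^T\mathsf p(\eta)$$
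is positive definite for $\eta\ne0$.

Commuting $(-1)^mP^2$ with $\eta\cdot x$ a total of $2m$ times gives a nonzero multiple of $\mathsf s(\eta)$. Doing so $2m-1$ times gives a nonzero multiple of an operator
$$Z(\eta)=\sum_j\partial_{\eta_j}\mathsf s(\eta)\,\partial_j+(\text{order }0),$$
polynomial in $\eta$. Thus both belong locally to $\mathfrak D_0$. Consider
$$Y_k=\int_{\mathbb R^n}\eta_k\int_0^1e^{-t\mathsf s(\eta)}Z(\eta)e^{-(1-t)\mathsf s(\eta)}\,dt\,d\eta .$$
The integral converges rapidly, together with all $x$-derivatives of its coefficients. After multiplication by a cutoff, $Y_k$ is a limit of elements of $\mathfrak D_0$ of order at most one.

By Duhamel's formula and integration by parts, the first-order part of $Y_k$ is
$$-\sum_j\Big(\int\eta_k\,\partial_{\eta_j}e^{-\mathsf s}\,d\eta\Big)\partial_j=C\partial_k,\qquad C=\int e^{-\mathsf s}\,d\eta>0 .$$
Both $C$ and, by Cayley–Hamilton, $C^{-1}$ belong locally to $\mathfrak D$. So the operators $C^{-1}Y_k$ define a local connection of the required kind. Patch these connections with a partition of unity. ∎

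Now let $\lambda\ne0$ be stable. Use the notation of Lemma 2.2, and put $\mathcal U=\mathcal B\cap C^\infty(M)$ with the $C^\infty$ topology.

Any $f_0\in\mathcal U$ can serve as the origin: replace $P$ by $e^{-f_0/2}Pe^{-f_0/2}$ and each $u_f$ by $e^{f_0/2}u_{f_0+f}$. For unit vectors $u,v\in\mathcal E$, apply Lemmas 2.2 and 4.1 to the orthogonal pair $u+v$, $u-v$. This gives
$$(B_1u_f,B_2u_f)=(B_1v_f,B_2v_f)\quad\text{on }M,\qquad B_1,B_2\in\mathfrak D,\ f\in\mathcal U. \tag{11}$$

Fix a unit vector $u\in\mathcal E$ and define
$$F_x(f)=\{Bu_f(x):B\in\mathfrak D\}\subset E_x,\qquad r(x)=\max_{f\in\mathcal U}\dim F_x(f).$$
Call $f$ *regular at $x$* if $\dim F_x(f)=r(x)$.

By elliptic bootstrapping, $f\mapsto u_f$ is analytic from $\mathcal B\cap C^s$ to $H^s$ for every $s$. Gram determinants of vectors $B_iu_f(x)$ are therefore continuous in $(x,f)$ and analytic along segments in $\mathcal U$. It follows that $r$ is lower semicontinuous, and that the functions regular at a given point form an open dense subset of $\mathcal U$.

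### 4.2. A substitute for unique continuation

**Lemma 4.3.** *The function $r$ is constant.*

*Proof.* Since $M$ is connected, it suffices to rule out a sequence $y_\nu\to x$ with $r(y_\nu)>r(x)$. By Baire's theorem, some $f\in\mathcal U$ is regular at $x$ and at every $y_\nu$. Move the origin to this $f$, and write $F_y=F_y(0)$.

Let $G=(P-\lambda+\Pi_0)^{-1}$. This is a classical pseudodifferential operator with principal symbol $\sigma_P^{-1}$. Write $k_\Psi$ for the Schwartz kernel of an operator $\Psi$.

**Step 1.** *Let $y\ne x$, $e\in F_x^\perp$ and $e'\in F_y$. If $B,B'\in\mathfrak D$ satisfy $Bu_0(x)=0$ and $B'u_0(y)=0$, then*
$$\big(k_{B'GB^*}(y,x)e,\,e'\big)=0. \tag{12}$$

Choose $B_i\in\mathfrak D$ such that the $B_iu_0(x)$ form a basis of $F_x$. By maximality, the $B_iu_f(x)$ form a basis of $F_x(f)$ for smooth $f$ near $0$. Orthogonal projection then gives
$$e_f\perp F_x(f),\qquad B_f=B-\sum_ic_i(f)B_i\quad\text{with}\quad B_fu_f(x)=0,$$
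where $e_0=e$ and $c_i(0)=0$. Both $e_f$ and $c_i(f)$ extend analytically to small $f\in C^s$ when $s$ is large.

Define a distribution supported at $x$ by $\theta_f(\phi)=(B_f\phi(x),e_f)$. For smooth $f$ it has two properties.

* It annihilates $\mathcal E_f$. Indeed, (11) gives $|B_fv_f(x)|=|B_fu_f(x)|=0$ for every unit $v\in\mathcal E$.
* It annihilates the derivative $\dot u_f$ in any smooth direction $h$. Indeed, differentiating $B_fu_f(x)=0$ gives $B_f\dot u_f(x)\in F_x(f)$.

Put
$$w_f=\big(P-\lambda(f)e^f+e^f\Pi_f\big)^{-1}\theta_f .$$
For large $s$, this is analytic in small $f\in C^s$, with values in a fixed negative Sobolev space. By interior elliptic regularity it is also analytic with values in $L^2(\Omega)$ whenever $x\notin\bar\Omega$.

Let $f$ be smooth. Pairing the defining equation of $w_f$ with $\mathcal E_f$ and using the first property gives $\Pi_fw_f=0$. Hence $(P-\lambda(f)e^f)w_f=\theta_f$. The second property now gives
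$$0=\langle w_f,(P-\lambda(f)e^f)\dot u_f\rangle=\langle w_f,(\dot\lambda+\lambda(f)h)e^fu_f\rangle=\lambda(f)\langle w_f,he^fu_f\rangle .$$
Thus $(u_f,w_f)=0$ away from $x$, and Lemma 4.1 applies near $y$. Since $B'u_0(y)=0$, it shows that $B'w_0(y)\perp F_y$. As $w_0=GB^*(e\delta_x)$, this is (12).

**Step 2.** For fixed $y,e,e'$, the left side of (12) is a bilinear form in $(B,B')\in\mathfrak D\times\mathfrak D$. It vanishes on a product of two subspaces of codimension at most $\operatorname{rk}E$. So its rank is at most $2\operatorname{rk}E$.

Take coordinates centred at $x$ in which the density at $x$ is Lebesgue measure, and an orthonormal frame. Write $y_\nu=\varepsilon_\nu z_\nu$ with $|z_\nu|=1$. After passing to a subsequence, $z_\nu\to z$ and $F_{y_\nu}\to F'$, where $\dim F'>\dim F_x$.

Fix $e\in F_x^\perp$ and $e'\in F'$, and choose $e'_\nu\in F_{y_\nu}$ converging to $e'$. Put
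$$\varphi(\xi)=\big(\sigma_P(x,\xi)^{-1}e,e'\big).$$
For multi-indices with $|\alpha|\ge m$, let $\gamma_\alpha$ be the inverse Fourier transform of $(i\xi)^\alpha\varphi$, restricted to $\mathbb R^n\setminus0$. It is homogeneous of degree $m-n-|\alpha|$. It is real analytic, because it is annihilated by the constant-coefficient elliptic operator with symbol $\det\sigma_P(x,\xi)$.

We use the standard leading asymptotics of kernels [T, Ch. 7, §2]. If $\Psi$ is classical of order $t\ge0$, then $\varepsilon^{n+t}k_\Psi(\varepsilon z,0)$ converges to the inverse Fourier transform of $\sigma_\Psi(0,\cdot)$, locally uniformly in $z\ne0$.

Take $B=\nabla^\alpha$ and $B'=\nabla^\beta$, using Lemma 4.2 and cut-off coordinate fields. Then
$$(-1)^{|\alpha|}\varepsilon_\nu^{\,n-m+|\alpha|+|\beta|}\big(k_{B'GB^*}(y_\nu,x)e,e_\nu'\big)\longrightarrow\partial^\beta\gamma_\alpha(z).$$
Rank bounds survive rescaling of rows and columns, and they survive limits. So the infinite matrix $(\partial^\beta\gamma_\alpha(z))_{\alpha,\beta}$ has finite rank.

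By analyticity, the $\gamma_\alpha$ span a finite-dimensional space. By homogeneity, $\gamma_\alpha=0$ for all large $|\alpha|$. For such $\alpha$, the function $\xi^\alpha\varphi$ is a polynomial. In particular $\xi_1^N\varphi$ and $\xi_2^N\varphi$ are polynomials for large $N$, and so $\varphi$ is a polynomial. Since it has degree $-m<0$, it vanishes.

Thus the invertible matrix $\sigma_P(x,\xi)^{-1}$ maps $F_x^\perp\otimes\mathbb C$ into the annihilator of $F'$. This forces $\dim F'\le\dim F_x$, a contradiction. ∎

### 4.3. Construction of the symmetry

Let $v\in\mathcal E$ be another unit vector. For $f$ regular at $x$, define $U_x(f)\in\operatorname{End}E_x$ by
$$U_x(f)\,Bu_f(x)=Bv_f(x)\quad(B\in\mathfrak D),\qquad U_x(f)=0\ \text{ on }F_x(f)^\perp .$$
This is well defined by (11).

By Lemma 4.3, the regular pairs $(x,f)$ form an open set. Near such a pair, choose $B_1,\dots,B_r$ so that the columns of $\mathbf u=(B_iu_f(x))_i$ form a basis of $F_x(f)$. With $\mathbf v=(B_iv_f(x))_i$ we have
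$$U_x(f)=\mathbf v(\mathbf u^T\mathbf u)^{-1}\mathbf u^T. \tag{13}$$
So $U$ is continuous on the regular pairs and smooth in $x$.

Fix $f$, and work on the open set where $f$ is regular. There $F(f)$ is a smooth subbundle whose sections are locally exactly the $Bu_f$, $B\in\mathfrak D$. Hence $\mathfrak D$ preserves the sections of $F(f)$. Being closed under adjoints, it also preserves those of $F(f)^\perp$. It follows that $U(f)$ commutes with $\mathfrak D$ on this open set. In particular it commutes with $P$ and is $\nabla$-parallel there.

Let $c$ be any piecewise smooth path in $M$ from $x$ to $y$, with parallel transport $\mathsf T_c$. We claim that
$$U_y(f)=\mathsf T_c\,U_x(f)\,\mathsf T_c^{-1}\quad\text{whenever $f$ is regular at $x$ and $y$}. \tag{14}$$

Every point has a neighbourhood $\mathcal O$ for which there is a nonempty open set $\mathcal V\subset\mathcal U$ such that a single formula (13) is valid on $\mathcal O\times\mathcal V$. If $c$ lies in $\mathcal O$, then (14) holds for $f\in\mathcal V$. After clearing the two Gram determinants, (14) becomes an identity that is analytic along segments in the convex set $\mathcal U$. So (14) holds for an open dense set of $f$.

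Subdividing a general path gives (14) for an open dense set of $f$. Continuity then gives the claim.

Finally, choose $f$ regular at every point of a countable dense subset of $M$. By (14), $U(f)$ extends from an open dense set to a smooth parallel section $U$ on $M$. By continuity, $UP=PU$ and $Uu_f=v_f$. Thus $U\in\mathcal A(P)$, and Lemma 2.2(3) gives $Uu=v$. As $u$ and $v$ were arbitrary, we have proved:

> **Every stable nonzero eigenspace is an irreducible $\mathcal A(P)$-module.**

With Lemma 2.1 this proves Theorem 1(1).

For part 2, take an eigenvalue of multiplicity $\ell$ that is stable under potentials. Absorbing the potential and a constant into $P$, we may assume that it is the eigenvalue $1$ of $P$. Suppose $f$ is small and $\lambda'$ is an eigenvalue of $e^{-f}P$ near $1$. Then $1$ is an eigenvalue of $P+(1-\lambda'e^f)$, so it has multiplicity $\ell$. Thus $\lambda'$ has multiplicity $\ell$, and the eigenvalue is also stable under weights. The displayed statement applies. ∎

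## 5. Proofs of Theorems 4 and 2

By (1), the eigenvalue problem for $P_{e^fg}$ is equivalent to $P_gu=\lambda e^{(b-a)f/2}u$. Moreover $\mathcal A(P_{e^fg})=\kappa^{-1}\mathcal A(P_g)\kappa$. So Lemma 2.1 and §4 give Theorem 4(1).

Now let $P_g$ be natural, with structure group $\mathsf G$, and let $W_{\mathbb R}$ be the underlying real representation. We claim that, for every metric,
$$\mathcal A(P_g)\subset\operatorname{End}_{\mathsf G}(W_{\mathbb R}). \tag{15}$$

Let $U\in\mathcal A(P_g)$, and let $\nabla$ now denote the Levi-Civita connection. Define $\mathsf p$ and $\mathsf s$ as in Lemma 4.2. The terms of orders $m$ and $m-1$ in $[P_g,U]=0$ give
$$[\mathsf p(\eta),U]=0,\qquad \sum_j\partial_{\eta_j}\mathsf p(\eta)\,\nabla_jU=0 .$$
Since $\mathsf p$ is parallel, $\nabla_jU$ also commutes with every $\mathsf p(\eta)$. Therefore $\sum_j(\partial_{\eta_j}e^{-\mathsf s})\nabla_jU=0$. Multiplying by $\eta_k$ and integrating over $\mathbb R^n$ gives $\nabla_kU=0$. So $U$ commutes with the holonomy.

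Statement (15) is conformally invariant. A conformal factor equal to $e^{t|x|^2}$ in normal coordinates shifts the curvature operator at the origin by a nonzero constant times $t\cdot\mathrm{Id}$. We may thus assume that the curvature operator is invertible at one point. The holonomy group is then all of $\mathsf G$, which proves (15).

**Proof of Theorem 4(2).** The algebra $\operatorname{End}_{\mathsf G}(W_{\mathbb R})$ is $\mathbb C$, $M_2(\mathbb R)$ or $\mathbb H$, according as $W$ has complex, real or quaternionic type. Its subalgebra $\mathcal A(P_g)$ contains $\mathbb C$, so it is either $\mathbb C$ or the whole algebra. The irreducible modules of these three algebras have real dimensions $2$, $2$ and $4$. ∎

**Proof of Theorem 2.** The Dirac operator $D$ is natural and conformally covariant. By (15), and since its symbol is Clifford multiplication, $\mathcal A(D)$ is exactly the real commutant of $Cl_n$ on the complex spinor module. By the classification of Clifford algebras [LM, Ch. I, §§4–5], this commutant is:

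| $n \bmod 8$ | $0,6,7$ | $1,5$ | $2,3,4$ |
|---|---|---|---|
| $\mathcal A(D)$ | $M_2(\mathbb R)$ | $\mathbb C$ | $\mathbb H$ |

Theorem 4(1) gives the stated multiplicities.

If $n\equiv3\pmod4$, apply Theorem 4(1) to $D\oplus(-D)$. The real volume element acts by opposite signs on the two Clifford modules. So every element of $\mathcal A(D\oplus(-D))$ is block diagonal, and an irreducible eigenspace lies in one summand. Hence $\lambda$ and $-\lambda$ cannot both be nonzero eigenvalues of $D$. ∎

## 6. Proof of Theorem 3

We work in case (H). By Lemma 2.1 and (2), it suffices to describe a stable eigenspace $\mathcal E=\ker(P-\lambda)$ with $\lambda>0$.

We use Aronszajn's unique continuation theorem [Ar]: an eigenform of $\Delta$ on a connected manifold that vanishes on a nonempty open set is zero. In particular, both components of a nonzero eigensection in $E_p$ are nonzero on an open dense set.

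Given a local orientation, define
$$S:E_p\to E_{n-1-p},\qquad S(\alpha,\beta)=\big({*\beta},\,(-1)^{p+1}{*\alpha}\big).$$
We have $*\delta\beta=(-1)^{p+1}d{*\beta}$ and $\delta{*\alpha}=(-1)^{p+1}{*d\alpha}$. So $S$ is an isometry commuting with $P$, $A$ and $\Delta$, and hence with $\mathfrak B$. On each $E_p$ we have $S^2=\pm1$. When $n=2p+1$, we have $S^2=(-1)^{p+1}$ on $E_p$.

Let $u=(\alpha,\beta)$ and $v=(\alpha',\beta')$ be unit vectors in $\mathcal E$, with values in $E_p$ and $E_{p'}$ respectively.

**Claim.** *On some nonempty open set, $v=au+bSu$ with real constants $a,b$.*

Work on an oriented coordinate ball $\Omega$. Lemma 2.2 and Proposition 3.1, applied to $u+v$ and $u-v$, give
$$(ABu,u)=(ABv,v)\qquad\text{for all }B\in\mathfrak B. \tag{16}$$
Both (16) and the claim are unchanged if $u$ or $v$ is replaced by its image under $S$. So we may assume $p,p'\le(n-1)/2$.

**Step 1: endomorphisms in $\mathfrak B$.** By (4), $R_0(\eta)=-\lambda^{-1}Q(\eta)$, where $Q(\eta)$ is the orthogonal projection onto $\ker\sigma_P(\eta)$. Let $\rho_j$ be the action of $\mathfrak{gl}_n$ on $\Lambda^j$ by derivations. For a unit covector $\eta$ we have $\rho_j(\eta\otimes\eta)=\eta\wedge\iota_\eta$, and so
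$$Q(\eta)|_{E_p}=\rho_p(\eta\otimes\eta)\oplus\big(1-\rho_{p+1}(\eta\otimes\eta)\big).$$

The differences $\eta\otimes\eta-\eta'\otimes\eta'$ of unit covectors span the trace-free symmetric matrices. Hence, at each point, the operators $(R_0(\eta)-R_0(\eta'))A$ span the endomorphisms
$$\bigoplus_p\big(\pi_p(h)\oplus\pi_{p+1}(h)\big),\qquad \pi_j=(n-2j)\rho_j,$$
where $h$ is trace-free and symmetric.

Such matrices $h$ generate the Lie algebra $\mathfrak{sl}_n$. Therefore the actions $\pi_j$ with $0<j<n/2$ are absolutely irreducible. Their dimensions are distinct and greater than one. Also $\pi_{n-j}=*\,\pi_j\,{*}^{-1}$, and $\pi_j=0$ for $j\in\{0,n/2,n\}$. The Jacobson density theorem now gives the following.

(†) *Given $x\in\Omega$, $0<j<n/2$ and $C\in\operatorname{End}\Lambda_x^j$, some bundle endomorphism in $\mathfrak B$ acts at $x$ as $C$ on each copy of $\Lambda^j$, as $*\,C\,{*}^{-1}$ on each copy of $\Lambda^{n-j}$, and as zero in all other degrees.*

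**Step 2: $p=p'$.** Suppose, say, that $p<p'$. Use (†) with $j=p'$ and $C=1$. The right side of (16) is at least $(n-2p')|\alpha'|^2$. The left side is $0$ or $-(n-2p')|\beta|^2$. So $\alpha'$ vanishes on $\Omega$, a contradiction.

**Step 3: the case $p<(n-1)/2$.** If $p\ge1$, then (†) with $j=p$ gives $\alpha\otimes\alpha=\alpha'\otimes\alpha'$. If $p=0$, then (†) with $j=1$ gives $\beta\otimes\beta=\beta'\otimes\beta'$. On a small ball, the corresponding components therefore agree up to a constant sign. The eigenvalue equation gives $v=\pm u$ there.

**Step 4: the case $n=2p+1$.** Here $A=1$ on $E_p$. Identify $E_p$ with $\Lambda^p\otimes\mathbb R^2$ by $(\alpha,\beta)\mapsto(\alpha,\gamma)$, where $\gamma=*\beta$. Then $S$ acts only on the factor $\mathbb R^2$, and
$$P=(-1)^{p+1}({*d})\otimes S.$$
By (†), after shrinking $\Omega$, the restriction of $\mathfrak B$ to $E_p$ contains all smooth sections of $\operatorname{End}\Lambda^p\otimes1$. In particular it contains $1-Q(\eta)$.

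In (4), the operators $K-P$ and $T$ act trivially on the factor $\mathbb R^2$. Hence
$$R_1(\eta)=Y\otimes1+|\eta|^{-2}\sigma_P(\eta)$$
for some differential operator $Y$. For a function $\phi$, the symbol calculus gives
$$[R_1(\eta),\phi]=-i\sum_j\partial_j\phi\;\partial_{\eta_j}R_0(\eta).$$

Since $Q$ is a projection, $(1-Q)(\partial_{\eta_j}Q)(1-Q)=0$. So $(1-Q)R_1(1-Q)$ commutes with functions. It is therefore a bundle endomorphism, of the form $Y'\otimes1+|\eta|^{-2}\sigma_P(\eta)$.

It follows that the restriction of $\mathfrak B$ contains $\sigma_P(\eta)$, a nowhere vanishing section of $\operatorname{End}\Lambda^p_{\mathbb C}\otimes S$. Matrix algebras are simple, so at each point (16) holds for all $B=C\otimes1$ and all $B=C\otimes S$. In other words, the tensors
$$\alpha\otimes\alpha+\gamma\otimes\gamma,\qquad \gamma\otimes\alpha+(-1)^{p+1}\alpha\otimes\gamma$$
are the same for $u$ and for $v$.

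If $p$ is odd, these tensors determine $\alpha+\gamma$ and $\alpha-\gamma$ up to signs. So at each point $v$ is one of $\pm u,\pm Su$. One of the four corresponding closed sets has nonempty interior, which gives the claim.

If $p$ is even, they determine $\alpha+i\gamma$ up to a phase. On a small ball where $\beta\ne0$, we thus have $v=e^{\theta S}u$ with $\theta$ smooth and real. Since $u$ and $v$ solve the same equation, $[P,\theta]u=0$. That is,
$$d\theta\wedge\alpha=0,\qquad\iota_{d\theta}\beta=0 .$$
Applying $d$ to the first equation gives $d\theta\wedge\beta=0$. With the second equation this gives $|d\theta|^2\beta=0$. So $\theta$ is constant, and the claim is proved.

**Step 5: conclusion.** Suppose $M$ is not orientable. By unique continuation, $v=au+bSu$ holds on the whole of the connected orientation cover. The deck transformation fixes $u$ and $v$ and changes the sign of $Su$. Hence $v=au$, and $\dim\mathcal E=1$.

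Suppose $M$ is orientable. Then $S$ is globally defined, and unique continuation gives $\mathcal E=\operatorname{span}(u,Su)$ for every nonzero $u\in\mathcal E$ with values in a single $E_p$. There are three cases.

* If $n\ne2p+1$, then $\mathcal E$ consists of one line in $E_p$ and one line in $E_{n-1-p}$.
* If $n=2p+1$ and $p$ is odd, then $S^2=1$. Choosing $u$ to be an eigenvector of $S$ gives $\dim\mathcal E=1$.
* If $n=2p+1$ and $p$ is even, then $S^2=-1$, so $\dim\mathcal E=2$.

By (2), this is Theorem 3. ∎
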